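\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage,booktabs,enumitem,mdframed}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{constr}{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\csd}{csd}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\Test}{Test}

\begin{document}

\title{Convex Set Disjointness Requires Communication\\ Superlinear in the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
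\maketitle

\begin{abstract}
Two players hold subsets of a known set of $n$ points in $\R^d$ and want to decide whether their convex hulls meet. Braverman, Kol, Moran and Saxena showed that the communication complexity of this problem lies between $\Omega(d\log(n/d))$ and $\tilde O(d^2\log n)$, and that the related task of learning a halfspace costs only $\tilde O(d\log n)$. This left open whether nearly linear dependence on $d$ is also possible for the decision problem. We prove that it is not: randomized protocols need $\Omega((d/\log d)^{3/2}\log n)$ bits once $n$ exceeds a fixed polynomial in $d$. The proof adapts the fiber construction that Basu, Jiang, Kerger and Molinaro used for mixed-integer optimization to a setting with no integer variables.

It follows that proper two-party learning of halfspaces is polynomially more expensive than improper learning. The same construction separates sparse systems of inequalities from sparse systems of equations. For feasibility up to an error $\eps$ over a list of polynomially many inequalities, it gives the tight bound $\tilde\Theta(d\log(1/\eps))$ when $\log^2 d\lesssim\log(1/\eps)\le\sqrt d$. For the exact problem, we do not determine where between $3/2$ and $2$ the exponent of $d$ lies.

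\vspace{0.3cm}
\noindent\textit{Keywords: Convex set disjointness, linear programming, communication complexity, lower bounds}
\end{abstract}

\section{Two-party convex feasibility}

Let $U\subseteq\R^d$ be a finite set known to two players, Alice and Bob. In \emph{convex set disjointness}, Alice is given $X\subseteq U$, Bob is given $Y\subseteq U$, and they must decide whether
\begin{equation}\label{eq:csd}
\conv(X)\cap\conv(Y)=\emptyset .
\end{equation}
By duality, this is a form of linear programming feasibility in which the constraints come from a known list and are divided between two machines. Only communication is charged for. Our protocols may use public randomness and any number of rounds, and must be correct with probability at least $2/3$ on every input. The cost of a protocol is the largest number of bits it exchanges. Logarithms are in base two, and $\tilde O,\tilde\Omega,\tilde\Theta$ suppress powers of $\log d$.

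\begin{definition}
We denote by $\csd(d,n)$ the maximum, over all $U\subseteq\R^d$ with $|U|\le n$, of the least cost of a protocol deciding~\eqref{eq:csd}.
\end{definition}

On the line, \eqref{eq:csd} amounts to comparing numbers, and on the vertices of a simplex it is set disjointness. A variant was considered by Lov\'asz and Saks~\cite{LS}. Kane, Livni, Moran and Yehudayoff~\cite{KLMY} studied the problem in connection with distributed learning. The best bounds we know of are those of Braverman, Kol, Moran and Saxena~\cite{BKMS}:
\begin{equation}\label{eq:known}
\Omega\big(d\log(n/d)\big)\ \le\ \csd(d,n)\ \le\ \tilde O\big(d^2\log n\big).
\end{equation}

There are several reasons to suspect that the left side of~\eqref{eq:known} is nearly the truth. First, if the hulls are promised to be disjoint, then $\tilde O(d\log n)$ bits suffice to agree on a classifier that separates $X$ from $Y$, although this classifier need not be a halfspace~\cite{BKMS}. Second, both answers to~\eqref{eq:csd} have certificates of $O(d\log n)$ bits: an intersection is witnessed by $d+2$ points, and halfspaces cut only $n^{O(d)}$ different subsets out of $U$. Fooling sets, and other lower bounds on nondeterministic communication, therefore cannot go beyond $O(d\log n)$. Third, cutting plane protocols do achieve nearly linear communication for combinatorial linear programs such as bipartite matching~\cite{BBEMN}.

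The known quadratic lower bound for linear programming does not decide the question. Vempala, Wang and Woodruff~\cite{VWW} proved a bound of $\tilde\Omega(d^2\beta)$ for constraints with $\beta$-bit coefficients, and it holds already for linear equations. Their constraints are dense, so the list of possible constraints has $\log n=\Theta(d\beta)$, and in our parameters the bound is again of order $d\log n$.

\subsection{Our contributions}

Table~\ref{table} compares our results with the earlier ones. In all statements, $d$ is at least a sufficiently large absolute constant.

\begin{table}[h]
\centering\footnotesize
\begin{tabular}{llll}
\toprule
Problem & Earlier lower bound & New lower bound & Upper bound\\
\midrule
Convex set disjointness & $\Omega(d\log n)$ \cite{BKMS} & $\tilde\Omega(d^{3/2}\log n)$ (Thm.~\ref{thm:main}) & $\tilde O(d^2\log n)$ \cite{BKMS}\\[2pt]
Proper learning & $\Omega(d\log n)$ \cite{BKMS} & $\tilde\Omega(d^{3/2}\log n)$ (Cor.~\ref{cor:learn}) & \\[2pt]
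Improper learning & $\Omega(d\log n)$ \cite{BKMS} & & $\tilde O(d\log n)$ \cite{BKMS}\\[2pt]
$\eps$-feasibility & & $\tilde\Omega(d\log\frac1\eps)$ (Thm.~\ref{thm:eps}) & $O(d\log\frac2\eps\,\log n)$\\
\bottomrule
\end{tabular}
\caption{Communication in dimension $d$ with a known list of $n\ge d^{900}$ points or inequalities. The lower bound in the last row is for $\log^2d\lesssim\log(1/\eps)\le\sqrt d$.}
\label{table}
\end{table}

\paragraph{Lower bounds.} The main result rules out nearly linear dependence on the dimension.

\begin{theorem}\label{thm:main}
For every $n\ge d^{900}$,
\[
\csd(d,n)=\Omega\left(\Big(\frac{d}{\log d}\Big)^{3/2}\log n\right).
\]
\end{theorem}

Since $n$ may be polynomial in $d$, no upper bound of the form $d^{3/2-\delta}(\log n)^{O(1)}$ with $\delta>0$ is possible. The number $900$ comes from the gadget size in a lifting theorem, and we have not tried to reduce it.

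The first consequence concerns learning. Each player holds labeled points of $U$, and some halfspace is consistent with all the labels. A \emph{proper learning protocol} outputs such a halfspace, as a function of the transcript and the public coins. The second consequence concerns constraint generation.

\begin{corollary}\label{cor:learn}
Let $n\ge d^{900}$.
\begin{enumerate}[label=(\roman*)]
\item There is a set of at most $n$ points in $\R^d$ over which every proper learning protocol for halfspaces has cost $\Omega((d/\log d)^{3/2}\log n)$.
\item There is a list of at most $n$ linear inequalities in $\R^d$ with the following property. Suppose that an unknown sublist is accessed through an oracle which, given a point, returns some violated member of the sublist or reports that there is none. Then every randomized algorithm that decides feasibility of the sublist needs $\Omega((d/\log d)^{3/2})$ queries in the worst case.
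\end{enumerate}
\end{corollary}

Our hard instances can be written with sparse constraints and short coefficients.

\begin{theorem}\label{thm:sparse}
There is a constant $C$ such that the following holds for all $\beta\ge C\log^2d$. Suppose each player holds linear inequalities in $d$ variables, each with $O(\log d)$ nonzero coefficients and with integer data of absolute value at most $2^\beta$. Deciding feasibility of the joint system requires $\Omega((d/\log d)^{3/2}\beta)$ bits.
\end{theorem}

For linear \emph{equations} of the same format, $O(d\beta\log d)$ bits suffice, because Alice can send a basis of her equations. Thus inequalities are polynomially harder than equations in the sparse regime. As usual, Theorem~\ref{thm:sparse} also bounds from below the product of the memory and the number of passes of a streaming algorithm for such systems.

\paragraph{Tight bounds at bounded precision.} With a tolerance in the constraints, our lower bound matches the cutting plane method.

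\begin{definition}
Let a nonempty polytope $Q\subseteq[-1,1]^d$ and a list of at most $n$ inequalities $\ip{g}{x}\le b$ with $\|g\|_1\le1$ be known to both players. In \emph{$\eps$-feasibility}, each player holds a sublist. They must accept if some point of $Q$ satisfies all their inequalities, and reject if every point of $Q$ violates one of them by more than $\eps$. We denote by $\lp(d,n,\eps)$ the least cost of a protocol, for the worst choice of $Q$ and of the list.
\end{definition}

\begin{theorem}\label{thm:eps}
For all $n\ge2$ and $\eps\in(0,1)$ we have $\lp(d,n,\eps)=O(d\log(2/\eps)\log n)$. There is a constant $C$ such that, if $n\ge d^{900}$ and $C\log^2d\le\log(1/\eps)\le\sqrt d$, then
\[
\lp(d,n,\eps)=\Omega\left(\frac{d\log(1/\eps)}{\log^2 d}\right).
\]
\end{theorem}

The upper bound is the familiar center of gravity protocol (compare~\cite{VWW,BBEMN}). The content of the lower bound is that the factor $\log(1/\eps)$ is needed even when each constraint can be named with $O(\log d)$ bits.

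\paragraph{Origin of the ideas.} Our starting point is the transfer theorem of Basu, Jiang, Kerger and Molinaro~\cite[Theorem 7]{BJKM}. They put a hard convex problem on each fiber $\{\bar x\}\times\R^d$, where $\bar x$ is a $0/1$ vector, and switch it off away from that fiber by a steep linear term in the distance to $\bar x$. All these problems share the same continuous variables, and yet their costs add up. We use the same device to make about $\sqrt d$ problems, each of cost about $d$, share one set of variables. In~\cite{BJKM}, integrality constraints keep solutions on the fibers. We have no such constraints, and the main work is to make the inequalities themselves force every solution onto the correct fiber.

The Boolean function that we encode follows a known pattern. It is a conjunction of functions with \emph{cheat sheets}, in the sense of Aaronson, Ben-David and Kothari~\cite{ABK}. It is modeled on the separations between query complexity and partition size due to G\"o\"os, Pitassi and Watson~\cite{GPW15}, where the exponent $3/2$ arises from the same count, and to Ambainis, Kokainis and Kothari~\cite{AKK}. We pass from queries to communication with the lifting theorem of~\cite{GPW17}. Encoding an index by a point on a convex curve is also standard; see for instance~\cite{KLMY}. What is new here is the realization of such a function by a linear system whose dimension is far below its query complexity.

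\subsection{Discussion and future avenues}

Theorem~\ref{thm:main} shows that the lower bound in~\eqref{eq:known} is off by a polynomial factor, but it does not close the gap. A stage of our construction costs about $k^2$ queries. It borrows about $k^2$ shared variables and needs about $k$ variables of its own. The choice $k\approx\sqrt d$ allows about $\sqrt d$ stages, which gives the exponent $3/2$. We have not found a way to reuse the private variables of a finished stage, and we propose the following.

\begin{conj}
We have $\csd(d,n)\le d^{3/2}(\log n)^{O(1)}$ for all $n\ge d$.
\end{conj}

Theorem~\ref{thm:eps} shows that a harder family of instances with a list of polynomial size would have to use precision beyond $2^{-\tilde O(\sqrt d)}$. Our results also leave open the complexity of dense linear programs with $\beta$-bit data, for which they do not improve the bound of~\cite{VWW}.

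\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first define a Boolean function made of $t$ stages and show that each stage costs $\Omega(k^2)$ queries. We then split every input bit between the players, and encode the resulting problem by linear inequalities in $O(k^2\log k)$ variables. This dimension suffices for all $t\le k/2$.

Throughout, $k=2^\ell$ with $\ell\ge3$, the integer $t$ satisfies $1\le t\le k/2$, and $L:=2\ell+8$.

\subsection{A query problem in stages}

Let $R=R_1\cup R_2$ be a set of \emph{rows}, where $R_1$ and $R_2$ are disjoint and have $k$ elements each. The \emph{columns} are the $k$ strings in $\{0,1\}^\ell$. An \emph{address} is a set $a=\{r,r'\}$ with $r\in R_1$ and $r'\in R_2$. For every \emph{stage} $j\in[t]$, an input $z$ contains
\begin{itemize}
\item a \emph{matrix} of bits $z_j(r,c)$, indexed by rows and columns;
\item for every address $a$, a \emph{cell}, consisting of bits $z_j(a,r,i)$ for $r\in R$, $i\in[\ell]$, and a \emph{flag} $z_j(a)$.
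\end{itemize}
Thus a cell names one column for each row. The number of input bits is $N=tk^2(2k\ell+3)\le k^5$.

\begin{definition}\label{def:valid}
An input $z$ is \emph{valid} if there are addresses $a_1,\dots,a_t$ such that the following hold, where $c_j(r):=(z_j(a_j,r,i))_{i\in[\ell]}$.
\begin{enumerate}[label=(V\arabic*),leftmargin=36pt]
\item If $r\in a_j$, then $z_j(r,c)=1$ for all $c$. If $r\notin a_j$, then $z_j(r,c_j(r))=0$.
\item The addresses $a_1,\dots,a_t$ are pairwise disjoint.
\item For every row $r$ and column $c$, the set $J(r,c):=\{j: r\notin a_j,\ c_j(r)=c\}$ has fewer than $L$ elements.
\end{enumerate}
By (V1), the addresses are determined by $z$. On valid inputs we define $F(z):=\bigwedge_{j=1}^t z_j(a_j)$.
\end{definition}

\begin{lemma}\label{lem:query}
A randomized decision tree that computes $F$ with error at most $1/3$ on every valid input has depth at least $tk^2/320$.
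\end{lemma}

\begin{proof}
Draw $z$ as follows. Choose $(a_1,\dots,a_t)$ uniformly among sequences of pairwise disjoint addresses, and choose all columns $c_j(r)$ uniformly and independently. Matrix $j$ has zeros exactly at the positions $(r,c_j(r))$ with $r\notin a_j$. In stage $j$, cell $a_j$ holds the columns $c_j(r)$ and the flag $1$, and all other cells are filled with zeros.

Conditions (V1) and (V2) always hold. Condition (V3) fails with probability at most $2k^2\binom tL k^{-L}\le 2k^2\,2^{-L}=1/128$. If $z$ is valid, then $F(z)=1$, and flipping the flag $z_j(a_j)$ gives a valid input with value $0$. The algorithm must therefore read this flag with probability at least $1/3$. Hence, for each $j$,
\begin{equation}\label{eq:flag}
\Pr[\,z_j(a_j)\text{ is read}\,]\ \ge\ \frac{127}{384}.
\end{equation}

Put $q:=k^2/64$. We claim that $z_j(a_j)$ is among the first $q$ queries to stage $j$ with probability at most $1/8$. Fix the coins of the algorithm and the input in all other stages. Then $a_j$ is uniform among $(k-t+1)^2\ge k^2/4$ addresses, each row belongs to $a_j$ with probability at most $2/k$, and the columns $c_j(r)$ remain uniform and independent of $a_j$.

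Define a \emph{reference input} by changing stage $j$ so that all cells are zero and the matrix has zeros exactly at $(r,c_j(r))$ for all $r\in R$. The \emph{reference run} is the run on this input, stopped after $q$ queries to stage $j$ if it has not ended earlier. It is independent of $a_j$. Let $Z$ be the number of zeros of matrix $j$ that it finds.

To bound $\mathbb E Z$, fix a row $r$ and the columns $c_j(r')$ for $r'\ne r$. Let $c^1,\dots,c^h$ be the distinct entries of row $r$ that the stopped run reads, in order, if all of them are answered by $1$. The zero of row $r$ is found with probability $h/k$. Entry $c^i$ is read whenever $c_j(r)\notin\{c^1,\dots,c^{i-1}\}$, so the expected number of queries to the row is at least $\sum_{i=1}^h(1-\frac{i-1}k)\ge h/2$. Thus the probability of finding the zero is at most $2/k$ times the expected number of queries to the row. Summing over rows gives $\mathbb EZ\le2q/k$.

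The true input differs from the reference input only in cell $a_j$ and in the two entries $(r,c_j(r))$ with $r\in a_j$. The reference run reads one of these bits with probability at most
\[
\frac{4q}{k^2}+\frac2k\,\mathbb EZ\ \le\ \frac{8q}{k^2}=\frac18 .
\]
If it does not, the true run makes the same first $q$ queries to stage $j$, and none of them is $z_j(a_j)$. This proves the claim.

By~\eqref{eq:flag}, stage $j$ receives more than $q$ queries with probability at least $127/384-1/8>1/5$. The expected total number of queries is thus at least $tq/5$.
\end{proof}

For an integer $M$ and a partial Boolean function $G$, the \emph{lifted problem} $G_M$ is defined as follows. For each input bit $\zeta$ of $G$, Alice holds an index $\pi^\zeta\in[M]$ and Bob holds a string $y^\zeta\in\{0,1\}^M$. The \emph{value} of $\zeta$ is the entry of $y^\zeta$ in position $\pi^\zeta$. The players are promised that these values form an input in the domain of $G$, and they must evaluate $G$ on it.

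\begin{theorem}[G\"o\"os, Pitassi and Watson~\cite{GPW17}]\label{thm:lift}
Let $G$ be a possibly partial Boolean function on $N'$ bits with bounded-error randomized query complexity $T$, and let $M=(N')^{256}$. Every randomized protocol for $G_M$ has cost $\Omega(T\log N')$.
\end{theorem}

Adding dummy input bits to $F$ changes neither its query complexity nor the communication complexity of $F_M$. Lemma~\ref{lem:query} and Theorem~\ref{thm:lift} therefore give the following.

\begin{corollary}\label{cor:lift}
If $M=(N')^{256}$ for an integer $N'\ge N$, then every randomized protocol for $F_M$ has cost $\Omega(tk^2\log M)$.
\end{corollary}

\subsection{Testing a bit with linear inequalities}

Neither player knows the value of a bit of the lifted problem. Together they can still impose an inequality that is in force only when this value is wrong.

\begin{definition}
Let $\zeta$ be an input bit, let $b\in\{0,1\}$, and let $v=(v_1,v_2)$, $\alpha$ and $\sigma$ be linear forms in some real variables. In $\Test(\zeta,b;\,v,\alpha,\sigma)$, Alice holds the inequality
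\begin{equation}\label{eq:alice}
v_2-2\pi v_1+\pi^2\alpha\ \le\ \sigma\qquad\text{for }\pi=\pi^\zeta,
\end{equation}
and Bob holds the inequalities
\begin{equation}\label{eq:bob}
v_2-2\nu v_1+(\nu^2-1)\alpha\ \ge\ -\sigma\qquad\text{for all }\nu\in[M]\text{ with }y^\zeta_\nu\ne b .
\end{equation}
We call $\sigma$ the \emph{slack} of the test.
\end{definition}

Each player can write down their inequalities without communication, and all of them come from a fixed list of $2M$ inequalities.

\begin{lemma}\label{lem:test}
Consider $\Test(\zeta,b;\,v,\alpha,\sigma)$ at a given point, and write $\pi=\pi^\zeta$.
\begin{enumerate}[label=(\alph*)]
\item If the value of $\zeta$ is not $b$ and no inequality of the test is violated by more than $\eta$, then $\alpha\le2\sigma+2\eta$.
\item Suppose that $\alpha,\sigma\ge0$ and $v=\alpha(\pi,\pi^2)$. If $\alpha=0$ or the value of $\zeta$ is $b$, then the test is satisfied.
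\item If $\sigma\ge4M^2\max\{\|v\|_\infty,|\alpha|\}$, then the test is satisfied.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), Bob holds~\eqref{eq:bob} for $\nu=\pi$, and we subtract it from~\eqref{eq:alice}. In (b), the left side of~\eqref{eq:alice} is $0$, and that of~\eqref{eq:bob} is $\alpha((\pi-\nu)^2-1)$. The latter is nonnegative, because either $\alpha=0$ or Bob's indices $\nu$ all differ from $\pi$. In (c), every left side has absolute value at most $(1+2M+M^2)\max\{\|v\|_\infty,|\alpha|\}\le\sigma$.
\end{proof}

\subsection{Placing all stages on the same variables}

\paragraph{The plan.} Stage $j$ works at a scale $w_j$, with $w_1\gg w_2\gg\cdots$. It has variables $u_{j,r}$ that select an address and variables $p_{j,r,i}$ that select a column in each row. In the intended solution, these are $w_j$ times a $0/1$ vector, and they play the part of the integer variables of~\cite{BJKM}. The tests for cell $a$ have a slack that grows steeply with the distance from the fiber on which $a$ is selected. All $k^2$ cells of a stage can then be tested on the same variables.

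The matrix entries $z_1(r,c),\dots,z_t(r,c)$ also share their variables. These are the coefficients of one polynomial $P_{r,c}$, which stage $j$ evaluates at $j$. In the intended solution, this polynomial serves the one stage, if any, whose address contains $r$. By (V3), it can vanish at all stages that point to $(r,c)$. The remaining stages are protected by their slack. The part of this slack that depends on the selected column needs to absorb only the later, much smaller stages, so its slope can be small. This small slope will force solutions onto the right fiber.

\paragraph{The system.} Set
\[
B:=4M^4k^L,\qquad K:=16k\ell B^2 .
\]

\begin{mdframed}
\begin{constr}\label{constr}
\textbf{Variables.} For $j\in[t]$, $r\in R$, $i\in[\ell]$ and $b\in\{0,1\}$, there are scalars $w_j$, $u_{j,r}$, $o_{j,r}$, $p_{j,r,i}$ and vectors $v_{j,r,i,b},\,v_j\in\R^2$. For every row $r$ and column $c$, there are the $2L$ coefficients of a polynomial map $P_{r,c}:\R\to\R^2$ of degree less than $L$.

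\medskip\noindent
\textbf{Public constraints.} The polytope $Q$ consists of the points with all coordinates in $[-B,B]$ that satisfy
\begin{align}
&w_1=1,\qquad w_j=Kw_{j+1}\quad(j<t),\label{eq:w}\\
&u_{j,r}\ge0,\qquad 0\le p_{j,r,i}\le w_j,\label{eq:range}\\
&\textstyle\sum_{r\in R_1}u_{j,r}=w_j,\qquad \sum_{r\in R_2}u_{j,r}=w_j,\label{eq:sum}\\
&o_{1,r}=0,\qquad o_{j+1,r}=o_{j,r}+u_{j,r}\quad(j<t),\label{eq:o}\\
&u_{s,r}+u_{j,r}\le w_s\quad(s<j).\label{eq:pair}
\end{align}

\noindent
\textbf{Distances to fibers.} For an address $a$ and a column $c$, define the linear forms
\[
\Delta_{j,a}:=2w_j-\sum_{r\in a}u_{j,r},\qquad
\Gamma_{j,r,c}:=\sum_{i:\,c_i=0}p_{j,r,i}+\sum_{i:\,c_i=1}(w_j-p_{j,r,i}).
\]

\noindent
\textbf{Private constraints.} For all $j,r,c,a,i$, the players hold the inequalities of
\begin{align}
&\Test\big(z_j(r,c),1;\ P_{r,c}(j),\ u_{j,r},\ Bo_{j,r}+\tfrac BK\Gamma_{j,r,c}\big),\tag{T1}\\
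&\Test\big(z_j(a,r,i),1;\ v_{j,r,i,1},\ p_{j,r,i},\ B\Delta_{j,a}\big),\tag{T2}\\
&\Test\big(z_j(a,r,i),0;\ v_{j,r,i,0},\ w_j-p_{j,r,i},\ B\Delta_{j,a}\big),\tag{T3}\\
&\Test\big(z_j(a),1;\ v_j,\ w_j,\ B\Delta_{j,a}\big).\tag{T4}
\end{align}
\end{constr}
\end{mdframed}

Note that $P_{r,c}(j)$ is linear in the coefficients of $P_{r,c}$. On $Q$ we have
\begin{equation}\label{eq:onQ}
w_j=K^{1-j},\qquad o_{j,r}=\sum_{s<j}u_{s,r},\qquad \Delta_{j,a}=\sum_{r\notin a}u_{j,r},\qquad\Gamma_{j,r,c}\ge0,
\end{equation}
so every slack is nonnegative there. The number of variables is
\begin{equation}\label{eq:dim}
m=t(3+4k+10k\ell)+4k^2L\ \le\ 13k^2\ell+35k^2\ \le\ 25k^2\ell .
\end{equation}
There are at most $2N$ tests, so the private inequalities come from a fixed list of size at most $4NM$. The polytope $Q$ is described by $O(N)$ inequalities.

In the next two lemmas we fix an instance of $F_M$. We write $z$ for the valid input formed by the values of its bits, and we use the notation of Definition~\ref{def:valid}.

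\begin{lemma}\label{lem:complete}
If $F(z)=1$, then some point of $Q$ satisfies all private constraints.
\end{lemma}

\begin{proof}
Let $w_j=K^{1-j}$. Put $u_{j,r}=w_j$ if $r\in a_j$ and $u_{j,r}=0$ otherwise, put $p_{j,r,i}=w_j\,z_j(a_j,r,i)$, and define $o_{j,r}$ by~\eqref{eq:o}. Then \eqref{eq:w}--\eqref{eq:o} hold, and~\eqref{eq:pair} follows from (V2). Moreover,
\begin{equation}\label{eq:far}
\Delta_{j,a}\ge w_j\quad\text{for }a\ne a_j,\qquad\qquad\Gamma_{j,r,c}\ge w_j\quad\text{for }c\ne c_j(r).
\end{equation}

\emph{The cells.} Each vector $v_{j,r,i,b}$ or $v_j$ appears in exactly one test with $a=a_j$. Set it to $\alpha(\pi,\pi^2)$, where $\alpha\in\{0,w_j\}$ and Alice's index $\pi$ are those of that test. Whenever $\alpha\ne0$, the tested bit has the required value. For (T2) and (T3) this follows from the choice of $p$, and for (T4) it follows from $F(z)=1$. So Lemma~\ref{lem:test}(b) applies. In a test with $a\ne a_j$, we have $\max\{\|v\|_\infty,|\alpha|\}\le M^2w_j$, and the slack is at least $Bw_j\ge4M^4w_j$ by~\eqref{eq:far}. So Lemma~\ref{lem:test}(c) applies.

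\emph{The matrices.} Fix $(r,c)$. If $r$ lies in none of $a_1,\dots,a_t$, set $P_{r,c}=0$. All tests (T1) for $(r,c)$ then hold by Lemma~\ref{lem:test}(b). Otherwise $r\in a_s$ for a unique $s$, and $s\notin J(r,c)$. Let $\pi$ be Alice's index for the bit $z_s(r,c)$, and set
\[
P_{r,c}(\xi):=w_s\,(\pi,\pi^2)\prod_{j\in J(r,c)}\frac{\xi-j}{s-j}.
\]
By (V3), the degree is less than $L$. The coefficients, and the values at points of $[t]$, are at most $M^2k^Lw_s$ in absolute value. We check (T1) for each stage $j$. Note that $u_{j,r}=0$ unless $j=s$.

\medskip\noindent\underline{Case 1: $j=s$.} Here $z_s(r,c)=1$ by (V1), and $P_{r,c}(s)=u_{s,r}(\pi,\pi^2)$. Lemma~\ref{lem:test}(b) applies.

\medskip\noindent\underline{Case 2: $j\in J(r,c)$.} Here $P_{r,c}(j)=0$ and $u_{j,r}=0$. Lemma~\ref{lem:test}(b) applies again.

\medskip\noindent\underline{Case 3: $j\ne s$ and $j\notin J(r,c)$.} If $j>s$, then $o_{j,r}=w_s$. If $j<s$, we use that $c\ne c_j(r)$, which gives $\Gamma_{j,r,c}\ge w_j\ge Kw_s$ by~\eqref{eq:far}. Either way the slack is at least $Bw_s=4M^2\cdot M^2k^Lw_s$, and Lemma~\ref{lem:test}(c) applies.

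\medskip
All coordinates of the point we have defined are at most $M^2k^L\le B$ in absolute value, so it lies in $Q$.
\end{proof}

For the converse, the cell tests bound the error in the selected columns by a large multiple of the error in the selected address. The matrix tests bound the error in the address by a much smaller multiple of the error in the columns. For an exact solution, both errors must therefore vanish, one stage after another. We give the argument with a tolerance, which is needed for Theorem~\ref{thm:eps}.

\begin{lemma}\label{lem:sound}
If $F(z)=0$, then every point of $Q$ violates some private constraint by more than $\eta:=K^{-2t-1}$.
\end{lemma}

\begin{proof}
Suppose that a point of $Q$ violates no private constraint by more than $\eta$. Write $\Delta_j:=\Delta_{j,a_j}$ and $S_j:=\Delta_1+\dots+\Delta_j$, with $S_0=0$. We claim that
\begin{equation}\label{eq:row}
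u_{j,r}\ \le\ 2BS_{j-1}+\frac{\Delta_j}{4k}+3\eta\qquad\text{for all }j\text{ and all }r\notin a_j .
\end{equation}

\noindent\underline{Case 1: $r\in a_s$ for some $s<j$.} By~\eqref{eq:pair}, we have $u_{j,r}\le w_s-u_{s,r}$. By~\eqref{eq:sum}, the right side is the sum of $u_{s,r'}$ over the other rows $r'$ in the same half of $R$ as $r$. None of these rows lies in $a_s$, so $u_{j,r}\le\Delta_s\le S_{j-1}$ by~\eqref{eq:onQ}.

\medskip\noindent\underline{Case 2: $r\notin a_s$ for all $s<j$.} Now~\eqref{eq:onQ} gives $o_{j,r}\le S_{j-1}$. Let $c=c_j(r)$. If $c_i=0$, then $z_j(a_j,r,i)=0$, and Lemma~\ref{lem:test}(a) applied to (T2) with $a=a_j$ gives $p_{j,r,i}\le2B\Delta_j+2\eta$. If $c_i=1$, then (T3) gives the same bound for $w_j-p_{j,r,i}$. Hence
\[
\Gamma_{j,r,c}\le2\ell(B\Delta_j+\eta).
\]
By (V1) we have $z_j(r,c)=0$. Lemma~\ref{lem:test}(a) applied to (T1) yields
\[
u_{j,r}\ \le\ 2Bo_{j,r}+\frac{2B}K\Gamma_{j,r,c}+2\eta\ \le\ 2BS_{j-1}+\frac{4\ell B^2}K\Delta_j+\Big(\frac{4\ell B}K+2\Big)\eta .
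\]
Since $K=16k\ell B^2$, this proves~\eqref{eq:row}.

\medskip
Sum~\eqref{eq:row} over the fewer than $2k$ rows outside $a_j$. By~\eqref{eq:onQ}, we obtain $\Delta_j\le4kBS_{j-1}+\Delta_j/2+6k\eta$, that is, $\Delta_j\le8kBS_{j-1}+12k\eta$. Therefore
\[
S_j+\eta\ \le\ (1+8kB)S_{j-1}+(1+12k)\eta\ \le\ K(S_{j-1}+\eta),
\]
and by induction $\Delta_j+\eta\le K^t\eta$ for all $j\in[t]$.

Since $F(z)=0$, some flag $z_j(a_j)$ is $0$. Lemma~\ref{lem:test}(a) applied to (T4) gives
\[
w_j\ \le\ 2B\Delta_j+2\eta\ \le\ 2BK^t\eta\ \le\ K^{t+1}\eta=K^{-t}.
\]
This contradicts $w_j=K^{1-j}\ge K^{1-t}$.
\end{proof}

\subsection{From inequalities to convex hulls}

The last step is the usual duality, in a form that keeps the set of points fixed.

\begin{lemma}\label{lem:farkas}
Let $\cL$ be a finite list of linear inequalities in $\R^m$. There are a set $U\subseteq\R^{m+1}$ with $|U|\le2|\cL|+2$ and maps $X(\cdot),Y(\cdot)$ from sublists of $\cL$ to subsets of $U$ such that $\cA\cup\cB$ is feasible if and only if $\conv X(\cA)\cap\conv Y(\cB)=\emptyset$.
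\end{lemma}

\begin{proof}
Identify each inequality with a vector $h\in\R^{m+1}$ for which it reads $\ip h{(x,1)}\ge0$. Let $e$ be the last unit vector. If $\cA\cup\cB$ is infeasible, Farkas' lemma provides multipliers $\lambda_h,\mu_h\ge0$ with
\begin{equation}\label{eq:farkas}
e+\sum_{h\in\cA}\lambda_hh=-\sum_{h\in\cB}\mu_hh .
\end{equation}
Fix such multipliers for each of the finitely many infeasible pairs $(\cA,\cB)$, and let $\Lambda$ exceed their sum for every pair. Define
\[
X(\cA):=\{e\}\cup\{e+\Lambda h:h\in\cA\},\qquad Y(\cB):=\{0\}\cup\{-\Lambda h:h\in\cB\},
\]
and $U:=X(\cL)\cup Y(\cL)$. For an infeasible pair, the left side of~\eqref{eq:farkas} lies in $\conv X(\cA)$ and the right side lies in $\conv Y(\cB)$. If instead $x$ is feasible, then $\ip{\cdot}{(x,1)}$ is at least $1$ on $X(\cA)$ and at most $0$ on $Y(\cB)$, so the hulls are disjoint.
\end{proof}

From now on, $k$ is the largest power of two with $26k^2\log k\le d$. Then
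\begin{equation}\label{eq:k}
k=\Theta\big(\sqrt{d/\log d}\,\big),\qquad m+k^2\le d,\qquad N\le k^5\le d^3 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=k/2$, $N'=\lfloor n^{1/300}\rfloor\ge d^3$ and $M=(N')^{256}$. Let $\cL$ consist of all public inequalities and all possible private inequalities of Construction~\ref{constr}. Then $|\cL|=O(NM)=O(n^{257/300})$, so $2|\cL|+2\le n$ for large $d$. Lemma~\ref{lem:farkas} gives a set $U$ of at most $n$ points in $\R^{m+1}\subseteq\R^d$.

Given an instance of $F_M$, Alice forms the sublist $\cA$ of the public inequalities and her private ones, and Bob forms the sublist $\cB$ of his private ones. By Lemmas~\ref{lem:complete}, \ref{lem:sound} and~\ref{lem:farkas}, the hulls of $X(\cA)$ and $Y(\cB)$ are disjoint exactly when $F(z)=1$. So a protocol for~\eqref{eq:csd} over $U$ solves $F_M$. By Corollary~\ref{cor:lift} and~\eqref{eq:k}, its cost is $\Omega(k^3\log M)=\Omega((d/\log d)^{3/2}\log n)$.
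\end{proof}

\section{Proofs of Corollary~\ref{cor:learn} and Theorem~\ref{thm:sparse}}

\begin{proof}[Proof of Corollary~\ref{cor:learn}]
For (i), take the set $U$ from the proof of Theorem~\ref{thm:main}. Given $X$ and $Y$, the players label $X$ positive and $Y$ negative and run the learning protocol. They answer ``not disjoint'' if it exceeds its cost or does not output a halfspace. Otherwise they exchange two bits to check the halfspace on their points, and answer ``disjoint'' exactly when it is consistent with all of them. If the hulls are disjoint, the labels are realizable, and the check succeeds with probability at least $2/3$. If the hulls meet, the check always fails, since a halfspace and its complement are both convex. The lower bound for $U$ now applies.

For (ii), take the list $\cL$ from the same proof. Both players run the algorithm on $\cA\cup\cB$, using public coins. To answer a query, Alice names a violated inequality of hers if there is one, and otherwise Bob does the same. This costs $O(\log n)$ bits per query and solves $F_M$, which requires $\Omega((d/\log d)^{3/2}\log n)$ bits.
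\end{proof}

For the remaining proofs we record the size of the coefficients. A private inequality is homogeneous. Its coefficient vector has $\ell_1$-norm at most
\begin{equation}\label{eq:norm}
3Mk^L+2M^2+4B\ \le\ 6B,
\end{equation}
where the three terms account for $v$, $\alpha$ and $\sigma$. Also, by the definition of $K$ and~\eqref{eq:k},
\begin{equation}\label{eq:logK}
\log K=\Theta(\log M+\log^2d).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Use Construction~\ref{constr} with $t=k/2$, and give the public constraints to Alice. A private inequality involves $O(L+\ell)=O(\log d)$ variables. Every public constraint involves at most three variables, except for the $2t$ equations~\eqref{eq:sum}. Replace each of these by a chain of equations for its partial sums. This adds at most $2tk\le k^2$ variables, so the dimension is at most $d$ by~\eqref{eq:k}. Write each equation as two inequalities, and multiply the private inequalities by $K$. By~\eqref{eq:norm}, all data are now integers of absolute value at most $6BK\le K^2$.

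Let $N'=\lfloor2^{\beta/C}\rfloor$ and $M=(N')^{256}$. Since $\beta/C\ge\log^2d$, we have $N'\ge d^3\ge N$, and~\eqref{eq:logK} gives $\log K=O(\beta/C)$. Hence $K^2\le2^\beta$ if $C$ is a large enough constant. By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, deciding feasibility solves $F_M$. Corollary~\ref{cor:lift} gives the bound $\Omega(k^3\log M)=\Omega((d/\log d)^{3/2}\beta)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:eps}}

The upper bound is a volume argument. For the lower bound, we use as many stages as the precision allows.

\paragraph{The upper bound.} We may assume that $Q$ is not a single point, and we measure volume in its affine hull. The players maintain a polytope $Q'\subseteq Q$, starting with $Q$. If no inequality of theirs is violated by more than $\eps$ at the centroid of $Q'$, they accept. Otherwise one of them names such an inequality $\ip gx\le b$, using $O(\log n)$ bits, and both intersect $Q'$ with $\{x:\ip gx\le b+\eps\}$. By Gr\"unbaum's theorem~\cite{Gru}, a halfspace that excludes the centroid of a convex body contains at most a fraction $1-1/\mathrm e$ of its volume. The players reject once the volume of $Q'$ is less than $(\eps/2)^d$ times that of $Q$. So there are $O(d\log(2/\eps))$ rounds.

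The protocol never accepts an instance that must be rejected. If $x^*\in Q$ satisfies all inequalities of the players, then no point of $x^*+\frac\eps2(Q-x^*)\subseteq Q$ is ever removed, because $\|g\|_1\le1$ and $Q\subseteq[-1,1]^d$. In this case the protocol cannot reject.

\paragraph{The lower bound.} Take $N'=d^3$ and $M=(N')^{256}$. The list of private inequalities has size at most $4NM\le n$, and $\log K=\Theta(\log^2d)$ by~\eqref{eq:logK}. The number $K$ does not depend on $t$, so we may set
\[
t:=\left\lfloor\frac{\log(1/\eps)}{2\log K}\right\rfloor-1 .
\]
If $C$ is large enough, then $t\ge1$ and $t=\Theta(\log(1/\eps)/\log^2d)$. Since $\log(1/\eps)\le\sqrt d$, we also have $t\le k/2$ for large $d$.

In Construction~\ref{constr}, substitute $x=Bx'$, which maps $Q$ into $[-1,1]^m$, and add zero coordinates to reach dimension $d$. Divide every private inequality by $K$. By~\eqref{eq:norm}, the coefficient vectors now have $\ell_1$-norm at most $6B^2/K\le1$. If $F(z)=1$, the instance is feasible by Lemma~\ref{lem:complete}. If $F(z)=0$, then by Lemma~\ref{lem:sound} every point of the rescaled polytope violates an inequality by more than $K^{-2t-2}\ge\eps$. A protocol for $\eps$-feasibility therefore solves $F_M$, and Corollary~\ref{cor:lift} with~\eqref{eq:k} gives
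\[
\lp(d,n,\eps)=\Omega(tk^2\log d)=\Omega\left(\frac{d\log(1/\eps)}{\log^2d}\right).
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ABK}
S.~Aaronson, S.~Ben-David and R.~Kothari.
Separations in query complexity using cheat sheets.
In \emph{Proceedings of STOC}, 2016.

\bibitem{AKK}
A.~Ambainis, M.~Kokainis and R.~Kothari.
Nearly optimal separations between communication (or query) complexity and partitions.
In \emph{Proceedings of CCC}, 2016.

\bibitem{BJKM}
A.~Basu, H.~Jiang, P.~Kerger and M.~Molinaro.
Information complexity of mixed-integer convex optimization.
\emph{Mathematical Programming}, 2025. arXiv:2308.11153.

\bibitem{BBEMN}
J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay and D.~Nanongkai.
Nearly optimal communication and query complexity of bipartite matching.
In \emph{Proceedings of FOCS}, 2022.

\bibitem{BKMS}
M.~Braverman, G.~Kol, S.~Moran and R.~R.~Saxena.
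Near optimal distributed learning of halfspaces for two parties.
In \emph{Proceedings of COLT}, 2021.
Preprint title: Convex set disjointness, distributed learning of halfspaces, and LP feasibility.

\bibitem{GPW15}
M.~G\"o\"os, T.~Pitassi and T.~Watson.
Deterministic communication vs.\ partition number.
\emph{SIAM Journal on Computing}, 47(6), 2018.

\bibitem{GPW17}
M.~G\"o\"os, T.~Pitassi and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem{Gru}
B.~Gr\"unbaum.
Partitions of mass-distributions and of convex bodies by hyperplanes.
\emph{Pacific Journal of Mathematics}, 10(4):1257--1261, 1960.

\bibitem{KLMY}
D.~Kane, R.~Livni, S.~Moran and A.~Yehudayoff.
On communication complexity of classification problems.
In \emph{Proceedings of COLT}, 2019.

\bibitem{LS}
L.~Lov\'asz and M.~Saks.
Communication complexity and combinatorial lattice theory.
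\emph{Journal of Computer and System Sciences}, 47(2), 1993.

\bibitem{VWW}
S.~Vempala, R.~Wang and D.~P.~Woodruff.
The communication complexity of optimization.
In \emph{Proceedings of SODA}, 2020.

\end{thebibliography}

\end{document}
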